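\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\psum}{\sideset{}{^*}\sum}

\title[Fourth moments on the three-torus]{Lattice rectangles on the sphere and the fourth moment of eigenfunctions on the three-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Laplace eigenfunction of frequency $\lambda\geq2$ on a flat three-dimensional torus satisfies $\|\varphi\|_4\ll(\log\lambda)^{1/8}\|\varphi\|_2$. The exponent is half of the exponent $1/4$ that is optimal for the paraboloid, and the estimate becomes false if the eigenvalue is allowed to vary by $\lambda^\eps$. We also obtain bounds independent of $\lambda$ for eigenfunctions with frequencies in a cap of radius $\lambda^{1-\delta}$, and for the variance of the mass of an arbitrary eigenfunction in balls of radius at least $\lambda^{-1+\delta}$. The proofs are elementary and the constants are effective.
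\end{abstract}

\maketitle

\section{Introduction}

The $L^p$-norms of Laplace eigenfunctions measure how strongly these functions can concentrate. On a flat torus an eigenfunction is an exponential sum over the lattice points of a sphere, and its even moments count additive relations between those points. For the two-dimensional torus, Cooke and Zygmund proved that $\|\varphi\|_4\ll\|\varphi\|_2$ uniformly in the eigenvalue \cite{Cooke,Zygmund}. Whether the same is true in dimension three is a long-standing problem. The additive relations in question are the rectangles inscribed in the sphere, and the divisor bound controls their number up to a small power of the radius.

\begin{thm}\label{thm:Bourgain}\cite{Bourgain93}
Let $\varphi$ be an eigenfunction on $\T^3=\R^3/\Z^3$ with eigenvalue $4\pi^2\lambda^2>0$. Then $\|\varphi\|_4\ll_\eps\lambda^\eps\|\varphi\|_2$ for every $\eps>0$.
\end{thm}

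The exponent $4$ is critical for curved surfaces in $\R^3$, and Theorem \ref{thm:Bourgain} is also a case of the decoupling theorem of Bourgain and Demeter \cite{BD}. Jing and Wu recently showed that any $n$ points on a sphere have additive energy $O_\eps(n^{2+\eps})$ \cite{JW}. For the paraboloid the exact loss is known. It is the fourth root of a logarithm, by work of Pach--Sharir and Herr--Kwak for exponential sums \cite{PS,HK} and of Lai--Xu for decoupling \cite{LX}.

Our main result is that lattice points on spheres do strictly better. Throughout, $Q$ is a positive definite ternary quadratic form with $Q(\Z^3)\subset\Z$, $N$ is a positive integer, and
\begin{align}\label{eq:phi}
\varphi(\theta)=\sum_{x\in\cE}c_x\,e^{2\pi i\langle x,\theta\rangle},\qquad \cE=\{x\in\Z^3\mid Q(x)=N\},
\end{align}
with arbitrary complex coefficients $c_x$. When $Q$ is the sum of three squares, these are the eigenfunctions on $\T^3$ with $\lambda=\sqrt N$. Implied constants without a subscript are absolute and effective. In particular they do not depend on $Q$.

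\begin{thm}\label{thm:main}
For all $Q$, $N$ and $\varphi$ as in \eqref{eq:phi},
\begin{align*}
\|\varphi\|_4\ll(\log 2N)^{1/8}\,\|\varphi\|_2 .
\end{align*}
\end{thm}

Thus every subset $A\subset\cE$ contains $O(|A|^2\sqrt{\log 2N})$ rectangles. Irrational tori are easier to treat, and we obtain the following statement.

\begin{coro}\label{coro:flat}
Let $M$ be a flat three-dimensional torus. Every eigenfunction on $M$ with eigenvalue $4\pi^2\lambda^2$, $\lambda\geq2$, satisfies $\|\varphi\|_4\ll_M(\log\lambda)^{1/8}\|\varphi\|_2$.
\end{coro}

The theorem needs the frequencies to lie exactly on one sphere. For $s=a^2+b^2$, the integer point $(2ma,\,2mb,\,2m^2-s)$ has squared length $4m^4+s^2$. Hence for $N=4m^4$ the shell $N\leq|x|^2\leq N+N^\eps$ contains an affine copy of the discrete paraboloid $\{(a,b,a^2+b^2)\}$ with $|a|,|b|\ll N^{\eps/4}$. The sum over this copy has $\|\varphi\|_4\gg_\eps(\log N)^{1/4}\|\varphi\|_2$; see \cite[Lemma 5.2]{LX}. So no argument that applies to such shells, decoupling included, can reach an exponent below $1/4$.

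We do not obtain the uniform bound for all eigenfunctions. In dimension two, uniform bounds have recently been extended to $p<6$ by Xie and Zhang \cite{XZ}, and to all finite $p$ by Zhang and Zhang \cite{ZZ}. The latter work rests on a case of Vojta's height inequality due to OpenAI. That inequality may well bear on dimension three too, but it plays no role here.

\subsection{Uniform bounds and mass in small balls}

The arithmetic part of our argument gives a weighted estimate for the Fourier coefficients of $|\varphi|^2$. These coefficients vanish unless $Q(k)\leq4N$, so that all terms below are nonnegative.

\begin{thm}\label{thm:weighted}
For all $Q$, $N$ and $\varphi$ as in \eqref{eq:phi},
\begin{align*}
\sum_{k\in\Z^3\setminus\{0\}}\Big|\widehat{|\varphi|^2}(k)\Big|^2\log\frac{4N}{Q(k)}\ll(\log 2N)\,\|\varphi\|_2^4 .
\end{align*}
\end{thm}

In particular, the frequencies $k$ with $Q(k)\leq N^{1-\delta}$ contribute $O(\delta^{-1})\|\varphi\|_2^4$ to $\|\varphi\|_4^4$. This gives the uniform bound on caps of any polynomially small angular size.

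\begin{coro}\label{coro:caps}
Let $0<\delta\leq1$, and suppose that $Q(x-x')\leq N^{1-\delta}$ whenever $c_xc_{x'}\neq0$. Then $\|\varphi\|_4\ll\delta^{-1/4}\|\varphi\|_2$.
\end{coro}

For general eigenfunctions, the uniform bound holds once $|\varphi|^2$ is averaged slightly above the wavelength.

\begin{coro}\label{coro:mass}
Let $\varphi$ be an eigenfunction on the standard torus $\T^3$ with $\|\varphi\|_2=1$ and $\lambda\geq2$. For $0<\delta<1$ and $\lambda^{-1+\delta}\leq R\leq1/2$,
\begin{align*}
\int_{\T^3}\left(\frac{1}{\operatorname{vol}B_R}\int_{B_R(\theta)}|\varphi|^2-1\right)^2d\theta\ll\frac1\delta .
\end{align*}
\end{coro}

\begin{proof}
Averaging over $B_R$ multiplies the $k$-th Fourier coefficient by a factor $O(\min(1,(R|k|)^{-2}))$. The frequencies $0<|k|\leq\lambda^{1-\delta/2}$ contribute $O(\delta^{-1})$ by Theorem \ref{thm:weighted}. By Theorem \ref{thm:main}, the others contribute $O(\lambda^{-2\delta}\log\lambda)=O(\delta^{-1})$.
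\end{proof}

\subsection{The product formula and the maximum principle}

The shape of a rectangle in $\cE$ is described by three rational numbers with $a_1+a_2+a_3=1$. Fixing any one of the corresponding vectors confines the vertices to a circle, up to sign. We study the rational number $\prod_i(1-a_i)/a_i$, which is large when the rectangle is small. Positivity along the circles shows that, on average over rectangles, each prime divides its denominator at least as often as its numerator. The error comes only from degenerate rectangles and totals $O(\log 2N)$. The product formula then gives Theorem \ref{thm:weighted}. At odd primes not dividing $N$, the positivity is a weighted form of the argument of Cilleruelo and C\'ordoba for lattice points on short arcs \cite{CC}. At the other primes we add a discrete form of the positivity of logarithmic energy, familiar from non-archimedean potential theory \cite{BR}.

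Theorem \ref{thm:weighted} bounds the fourth moment on a cap of angular size $r$ by $O(1+\log 2N/\log(1/r))$. We then show that passing from the whole sphere to such a cap costs a constant factor and an \emph{additive} error $O(\log(1/r))$. Balancing the two terms gives $\sqrt{\log 2N}$. For this step we adapt the second-derivative argument of Lai and Xu \cite[\S2]{LX} from the paraboloid to the sphere. The variations and the sum of squares are theirs. We replace their entropy by the logarithm of the variance, and we control an extra curvature term by iterating over scales.

\section{Rectangles and Additive Energy}

\subsection{Normalization}

From now on $\R^3$ carries the inner product $x\cdot y$ for which $|x|^2=Q(x)/N$, so that $\cE$ lies on the unit sphere. We assume that $\cE$ is not empty, and we write $t^+=\max(t,0)$.

For a nonempty set $A\subset\cE$ and a probability vector $q$ on $A$, define
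\begin{align*}
E(q)=\sum_{\substack{x_1,\dots,x_4\in A\\x_1+x_2=x_3+x_4}}\sqrt{q(x_1)q(x_2)q(x_3)q(x_4)},\qquad \Lambda(A)=\max_qE(q).
\end{align*}
If $\|\varphi\|_2=1$ and $q(x)=|c_x|^2$, then $\|\varphi\|_4^4\leq E(q)$, with equality for nonnegative coefficients. Hence $\Lambda(A)^{1/4}$ is the best constant in the inequality $\|\varphi\|_4\leq C\|\varphi\|_2$ for sums with frequencies in $A$. By H\"older's inequality, any functions $f_1,\dots,f_4\geq0$ on $A$ satisfy
\begin{align}\label{eq:Holder}
\sum_{x_1+x_2=x_3+x_4}f_1(x_1)f_2(x_2)f_3(x_3)f_4(x_4)\leq\Lambda(A)\prod_{i=1}^4\|f_i\|_{\ell^2}.
\end{align}

\begin{lm}\label{lm:rectangle}
Let $x_1,\dots,x_4$ be unit vectors with $x_1+x_2=x_3+x_4$. Then $x_1+x_2$, $x_1-x_3$ and $x_1-x_4$ are pairwise orthogonal, and their squared lengths add up to $4$.
\end{lm}

\begin{proof}
Put $m=(x_1+x_2)/2$, $h=x_1-x_3$ and $h'=x_1-x_4$. The four points are $m\pm(h+h')/2$ and $m\pm(h-h')/2$. As they have equal length, $m\cdot(h\pm h')=0$ and $|h+h'|=|h-h'|$. This gives the orthogonality, and the last claim follows from $2x_1=2m+h+h'$.
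\end{proof}

\subsection{Zero-sum quadruples}\label{sec:quadruples}

Changing the signs of $x_3$ and $x_4$ puts the three vectors of Lemma \ref{lm:rectangle} on an equal footing. For $x_1,\dots,x_4\in\cE$ with $x_1+x_2+x_3+x_4=0$, set
\begin{align*}
k_i=x_1+x_{i+1},\qquad a_i=\frac{|k_i|^2}{4}=\frac{Q(k_i)}{4N}\qquad(i=1,2,3).
\end{align*}
We call the quadruple \emph{proper} if no $k_i$ vanishes. In that case
\begin{align}\label{eq:ai}
a_1+a_2+a_3=1,\qquad 0<a_i<1,\qquad 4Na_i\in\Z .
\end{align}

Until the end of Section \ref{sec:local} we fix a function $f\geq0$ on $\cE$ with $f(-x)=f(x)$ and $\sum_xf(x)^2=1$. For a function $X$ on proper quadruples we write
\begin{align*}
[X]=\sum_{\text{proper}}f(x_1)f(x_2)f(x_3)f(x_4)\,X(x_1,x_2,x_3,x_4).
\end{align*}
Permuting $x_2,x_3,x_4$ permutes $a_1,a_2,a_3$ and preserves the weights. So if $X$ is a function of $(a_1,a_2,a_3)$, then $[X]$ is unchanged by permuting the indices.

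\subsection{Circles}\label{sec:circles}

For $k\in\Z^3$ with $0<|k|<2$, let
\begin{align*}
\cC_k=\{x\in\cE\mid k-x\in\cE\},\qquad\omega(x)=f(x)f(k-x),\qquad\Omega_k=\sum_{x\in\cC_k}\omega(x)^2 .
\end{align*}
Note that
\begin{align}\label{eq:diagonal}
\sum_k\Omega_k\leq\Big(\sum_xf(x)^2\Big)^2=1 .
\end{align}
The zero-sum quadruples with $k_1=k$ are $(x,\,k-x,\,-x',\,x'-k)$ with $x,x'\in\cC_k$. Such a quadruple has weight $\omega(x)\omega(x')$, and it is proper unless $x'=x$ or $x'=k-x$. We write $\sum^*$ for the sum over the proper pairs $(x,x')$, and abbreviate the weight to $\omega\omega'$. The improper pairs have total weight $2\Omega_k$.

Put $a=a_1=|k|^2/4$. The vectors $2x-k$, $x\in\cC_k$, lie in the plane $k^\perp$ and have squared length $4(1-a)$. Identify this plane with $\C$ by a linear similarity sending one of them to $1$, and let $u(x)$ be the image of $2x-k$. Then $|u(x)|=1$, and $u(x)$ is algebraic because its real part is rational. Set
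\begin{align*}
z=u(x)/u(x').
\end{align*}
The improper pairs are those with $z=\pm1$. From $k_2=x-x'$ and $k_3=x+x'-k$ we get
\begin{align}\label{eq:a2a3}
a_2=-(1-a)\frac{(z-1)^2}{4z},\qquad a_3=(1-a)\frac{(z+1)^2}{4z}.
\end{align}
Finally, choose an algebraic number $\mu$, depending only on $k$, with
\begin{align}\label{eq:mu}
\frac{(\mu-1)^2}{\mu}=\frac{4a}{1-a},\qquad\text{so that}\qquad(\mu-\mu^{-1})^2=\frac{16a}{(1-a)^2}.
\end{align}
Since $(z/\mu-1)(z\mu-1)=(z-1)^2-z(\mu-1)^2/\mu$, we have
\begin{align}\label{eq:factor}
1-a_3=a+a_2=-(1-a)\frac{(z/\mu-1)(z\mu-1)}{4z}.
\end{align}

\section{Valuations of Lattice Rectangles}\label{sec:local}

Fix a prime $p$ and an extension $v$ to $\overline\Q$ of the $p$-adic valuation $v_p$. For a proper quadruple put
\begin{align*}
\alpha_i=v(a_i),\qquad\beta_i=v(1-a_i),\qquad D_p=\sum_{i=1}^3(\alpha_i-\beta_i).
\end{align*}
The goal of this section is a lower bound for $[D_p]$. On a fixed circle $\cC_k$ we write $\alpha=\alpha_1$ and $\beta=\beta_1$; these depend only on $k$. For each $i$, exactly one of the following holds:
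\begin{align}\label{eq:cases}
\alpha_i>0=\beta_i,\qquad\alpha_i=0<\beta_i,\qquad\alpha_i=\beta_i\leq0 .
\end{align}
In particular $\alpha_i-\beta_i=\alpha_i^+-\beta_i^+$. We will also use that, for $y\in\overline\Q^\times$,
\begin{align}\label{eq:val}
v\left(\frac{(y\pm1)^2}{y}\right)\ \begin{cases}=-|v(y)|&\text{if }v(y)\neq0;\\ \geq0&\text{if }v(y)=0.\end{cases}
\end{align}

\subsection{Two positive kernels}

\begin{lm}\label{lm:energy}
Let $\rho,T\geq0$ and $\Phi(y)=\min\big((v(y-1)-\rho)^+,T\big)$, with $\Phi(1)=T$. On every circle $\cC_k$,
\begin{align*}
\psum\omega\omega'\big(\Phi(z/\mu)+\Phi(z\mu)-2\Phi(z)\big)\leq4T\,\Omega_k .
\end{align*}
\end{lm}

\begin{proof}
For $s\geq0$ the set $U_s=\{y\mid v(y-1)>s\}$ is a subgroup of $\overline\Q^\times$, and $\Phi=\int_\rho^{\rho+T}\mathbf 1_{U_s}\,ds$. For a coset $\gamma$ of $U_s$, let $\nu(\gamma)$ be the sum of $\omega(x)$ over all $x$ with $u(x)\in\gamma$. By Cauchy--Schwarz,
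\begin{align*}
\sum_{x,x'}\omega\omega'\,\mathbf 1_{U_s}(z\mu^{\pm1})=\sum_\gamma\nu(\gamma)\nu(\gamma\mu^{\pm1})\leq\sum_\gamma\nu(\gamma)^2=\sum_{x,x'}\omega\omega'\,\mathbf 1_{U_s}(z).
\end{align*}
Integrating over $s$, we see that the sum in the lemma is at most $0$ when it is extended to all pairs. The improper pairs have total weight $2\Omega_k$, and their summands are at least $-2T$.
\end{proof}

\begin{lm}\label{lm:triangle}
Let $\ell>0$, and let $\tau_\ell$ be the $2\ell$-periodic function equal to $\ell-2|t|$ for $|t|\leq\ell$. On every circle $\cC_k$,
\begin{align*}
\psum\omega\omega'\,\tau_\ell(v(z))\geq-2\ell\,\Omega_k .
\end{align*}
\end{lm}

\begin{proof}
Let $\sigma$ be the $2\ell$-periodic function equal to $1$ on $[0,\ell)$ and to $-1$ on $[\ell,2\ell)$. Then $\tau_\ell(t-t')=\frac12\int_0^{2\ell}\sigma(s+t)\sigma(s+t')\,ds$, and so
\begin{align*}
\sum_{x,x'}\omega\omega'\,\tau_\ell(v(z))=\frac12\int_0^{2\ell}\Big(\sum_x\omega(x)\,\sigma\big(s+v(u(x))\big)\Big)^2ds\geq0 .
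\end{align*}
The improper pairs have $v(z)=0$ and contribute $2\ell\,\Omega_k$.
\end{proof}

\subsection{The prime $2$}

At a single prime we can afford an error of size $\log 2N$, and Lemma \ref{lm:energy} is enough.

\begin{prop}\label{prop:two}
We have $[D_2]\geq-36\log_2(4N)$.
\end{prop}

\begin{proof}
Let $p=2$ and $L=\log_2(4N)\geq2$. By \eqref{eq:ai}, $|\beta_i|\leq L$. By symmetry, $[D_2]=-3[\beta_3-\alpha_2]$. Fix a circle and a proper pair on it. By \eqref{eq:a2a3} and \eqref{eq:factor},
\begin{align*}
\beta_3-\alpha_2=v(z/\mu-1)+v(z\mu-1)-2v(z-1).
\end{align*}
Now $v(y-1)=v(y-1)^++\min(v(y),0)$, and the function $\min(t,0)$ is concave. Therefore
\begin{align}\label{eq:two}
\beta_3-\alpha_2\leq v(z/\mu-1)^++v(z\mu-1)^+-2v(z-1)^+ .
\end{align}

We claim that $v(z/\mu-1)\leq3L$. We may assume that this valuation is positive. Then $v(z)=v(\mu)$, and so $v(z\mu-1)-v(z)\geq-|v(\mu)|$. By \eqref{eq:mu} and \eqref{eq:val}, $|v(\mu)|=(\beta-\alpha-2)^+\leq\beta^+$. Thus \eqref{eq:factor} gives
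\begin{align*}
\beta_3\geq v(z/\mu-1)+\beta-\beta^+-2,
\end{align*}
whence $v(z/\mu-1)\leq2L+2\leq3L$. The same holds with $\mu^{-1}$ in place of $\mu$.

Take $\rho=0$ and $T=3L$ in Lemma \ref{lm:energy}. By the claim, the right side of \eqref{eq:two} is at most $\Phi(z/\mu)+\Phi(z\mu)-2\Phi(z)$. Summing over $k$ and using \eqref{eq:diagonal}, we get $[\beta_3-\alpha_2]\leq12L$.
\end{proof}

\subsection{Odd primes}

Here the errors have to be summable over $p$. We use Lemma \ref{lm:energy} only up to depth $2v_p(N)$, and Lemma \ref{lm:triangle} for the rest.

\begin{prop}\label{prop:odd}
For every odd prime $p$,
\begin{align*}
[D_p]\geq-24\,v_p(N)-6\sum_{0<|k|<2}v_p\big(1-\tfrac14|k|^2\big)^+\,\Omega_k .
\end{align*}
\end{prop}

\begin{proof}
Put $T=2v_p(N)$. For $\{i,j,l\}=\{1,2,3\}$ define
\begin{align*}
m_i=\min(\alpha_j,\alpha_l)^+,\qquad b_i=\beta_i^+-m_i,\qquad e_i=\big(\alpha_i-\max(\alpha_j^+,\alpha_l^+)\big)^+ .
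\end{align*}
Since $1-a_i=a_j+a_l$, we have $0\leq b_i\leq\beta_i^+$. Since $a_1+a_2+a_3=1$, at least one $\alpha_i^+$ vanishes. If the other two are $s\geq s'$, then $\sum_im_i=s'$ and $\sum_ie_i=s-s'$. Hence $\sum_i\alpha_i^+=\sum_i(2m_i+e_i)$, and $D_p=\sum_i(m_i-b_i+e_i)$. By symmetry,
\begin{align}\label{eq:split}
\tfrac13[D_p]=\big[e_2-\min(b_3,T)\big]+\big[m_1-b_1+\min(b_1,T)\big].
\end{align}
We estimate both terms on a fixed circle $\cC_k$.

\medskip
\textbf{Step 1: The first term.}
Let $d(y)=(v(y-1)-|\alpha|/2)^+$, and note that $d(y^{-1})=d(y)$. We claim that every proper pair satisfies
\begin{align}\label{eq:claims}
e_2\geq2d(z),\qquad b_3\leq d(z/\mu)+d(z\mu).
\end{align}

For the first inequality, suppose that $d(z)>0$. Then $v(z)=v(z+1)=0$, so \eqref{eq:a2a3} gives $\alpha_3=\beta$ and $\alpha_2=\beta+|\alpha|+2d(z)$. In each case of \eqref{eq:cases} we have $\max(\alpha^+,\beta^+)=\beta+|\alpha|$. Thus $e_2=2d(z)$.

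For the second, suppose that $b_3>0$. Then $v(a+a_2)>\min(\alpha,\alpha_2)$, which forces $\alpha_2=\alpha$, and so $b_3=\beta_3-\alpha^+$. By \eqref{eq:a2a3} and \eqref{eq:mu}, both $(z-1)^2/z$ and $(\mu-1)^2/\mu$ have valuation $\alpha-\beta$. From \eqref{eq:cases} and \eqref{eq:val} we obtain
\begin{align*}
|v(z)|=|v(\mu)|=\beta^+ .
\end{align*}
Assume first that $\beta>0$, so that $\alpha=0$. Inverting $z$ or $\mu$ changes neither \eqref{eq:factor} nor $d(z/\mu)+d(z\mu)$, so we may take $v(z)=v(\mu)=\beta$. Then $v(z\mu-1)=0$, and \eqref{eq:factor} gives $b_3=\beta_3=v(z/\mu-1)=d(z/\mu)$.

Assume next that $\beta\leq0$. Then $v(z)=v(\mu)=0$ and $\beta-\alpha^+=-|\alpha|$, so \eqref{eq:factor} gives
\begin{align*}
b_3=v(z/\mu-1)+v(z\mu-1)-|\alpha| .
\end{align*}
The numbers $z\mu-1$ and $z/\mu-1$ differ by $z(\mu-\mu^{-1})$, which by \eqref{eq:mu} has valuation $(\alpha-2\beta)/2=|\alpha|/2$. Hence one of them has valuation at most $|\alpha|/2$, and $b_3\leq\max(d(z/\mu),d(z\mu))$. This proves \eqref{eq:claims}.

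Now apply Lemma \ref{lm:energy} with $\rho=|\alpha|/2$, so that $\Phi=\min(d,T)$. By \eqref{eq:claims}, $e_2\geq2\Phi(z)$ and $\min(b_3,T)\leq\Phi(z/\mu)+\Phi(z\mu)$. Therefore
\begin{align}\label{eq:step1}
\psum\omega\omega'\big(e_2-\min(b_3,T)\big)\geq-4T\,\Omega_k .
\end{align}

\medskip
\textbf{Step 2: The second term.}
Write $K=m_1-b_1+\min(b_1,T)$. We show that
\begin{align}\label{eq:step2}
\psum\omega\omega'\,K\geq-2\beta^+\,\Omega_k .
\end{align}
If $\beta\leq T$, then $b_1\leq T$ and $K=m_1\geq0$ for every proper pair. Suppose then that $\beta>T$, and put $t=|v(z)|$. When $t=0$, one of $z\pm1$ has valuation zero, because $p$ is odd. Together with \eqref{eq:a2a3} and \eqref{eq:val}, this shows that in all cases
\begin{align*}
\min(\alpha_2,\alpha_3)=\beta-t .
\end{align*}
Thus $m_1=(\beta-t)^+$ and $b_1=\min(t,\beta)$. By \eqref{eq:ai} each $\alpha_i$ is at least $-v_p(N)$, and so $t\leq\beta+T/2<2\beta$.

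If $t\leq\beta$, then $K\geq\beta-2t=\tau_\beta(t)$. If $t>\beta$, then $K=T-\beta\geq2t-3\beta=\tau_\beta(t)$. As $\tau_\beta$ is even, \eqref{eq:step2} follows from Lemma \ref{lm:triangle}.

\medskip
To conclude, sum \eqref{eq:step1} and \eqref{eq:step2} over $k$, and use \eqref{eq:diagonal} and \eqref{eq:split}.
\end{proof}

\subsection{The product formula: proof of Theorem \ref{thm:weighted}}

For a proper quadruple we have $(1-a_1)(1-a_2)\geq a_3$ and $1-a_3\geq a_2$. Hence
\begin{align*}
\log\frac1{a_1}\leq\log\prod_{i=1}^3\frac{1-a_i}{a_i}=-\sum_pD_p\log p .
\end{align*}
For $0<|k|<2$, the positive rational number $1-|k|^2/4$ has numerator at most $4N$, so that $\sum_pv_p(1-|k|^2/4)^+\log p\leq\log4N$. Propositions \ref{prop:two} and \ref{prop:odd}, together with \eqref{eq:diagonal}, therefore give
\begin{align}\label{eq:global}
\Big[\log\frac1{a_1}\Big]\leq(36+24+6)\log4N=66\log4N .
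\end{align}

Let $\|\varphi\|_2=1$ and choose $f(x)^2=(|c_x|^2+|c_{-x}|^2)/2$. For $0<|k|<2$,
\begin{align*}
\Big|\widehat{|\varphi|^2}(k)\Big|^2\leq\Big(\sum_{x\in\cC_k}|c_x||c_{x-k}|\Big)^2\leq4\Big(\sum_{x\in\cC_k}\omega(x)\Big)^2=4\psum\omega\omega'+8\,\Omega_k .
\end{align*}
Multiply by $\log(4N/Q(k))=\log(1/a_1)$, which lies between $0$ and $\log4N$, and sum over $k$. By \eqref{eq:global} and \eqref{eq:diagonal}, the result is $O(\log2N)$. The terms of Theorem \ref{thm:weighted} with $|k|\geq2$ vanish, so the proof is complete.\qed

\medskip
We record the form in which the theorem will be used. If the frequencies of $\varphi$ lie in a set of diameter at most $r\leq1$, then only vectors with $4N/Q(k)\geq4/r^2$ occur in it. By Parseval,
\begin{align}\label{eq:cap}
\Lambda(A)\ll1+\frac{\log2N}{\log(2/r)}\qquad\text{whenever }\operatorname{diam}A\leq r\leq1 .
\end{align}

\section{From Small Caps to the Whole Sphere}

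\subsection{The second variation}

Let $A\subset\cE$, and let $q$ be a probability vector on $A$. Define
\begin{align*}
\bar x=\sum_xq(x)\,x,\qquad y(x)=x-\bar x,\qquad V(q)=\sum_xq(x)|y(x)|^2 .
\end{align*}
Since $A$ lies on the unit sphere,
\begin{align}\label{eq:V}
V(q)=1-|\bar x|^2=\frac12\sum_{x,x'}q(x)q(x')|x-x'|^2 .
\end{align}
Let $\xi_1,\xi_2,\xi_3$ be an orthonormal basis. Following \cite[\S2.1]{LX}, we vary $q$ along the three lines
\begin{align*}
q_{j,s}(x)=q(x)\big(1+s\,\xi_j\cdot y(x)\big),\qquad j=1,2,3,
\end{align*}
where $y$ is kept fixed at its value for $q$. For small $|s|$ these are probability vectors with the same support as $q$. For a function $F$ of $q$, put
\begin{align*}
\cD F(q)=\sum_{j=1}^3\frac{d^2}{ds^2}F(q_{j,s})\Big|_{s=0}.
\end{align*}

\begin{lm}\label{lm:logV}
For every $\eta>0$ we have $\cD\log(V+\eta)\leq-\dfrac{2V^2}{3(V+\eta)}$.
\end{lm}

\begin{proof}
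Let $\Sigma$ be the covariance matrix of $q$, whose trace is $V$. The mean of $q_{j,s}$ is $\bar x+s\Sigma\xi_j$. By \eqref{eq:V}, $\cD V=-2\operatorname{tr}(\Sigma^2)\leq-\frac23V^2$. The logarithm is concave, so $\cD\log(V+\eta)\leq\cD V/(V+\eta)$.
\end{proof}

\begin{lm}\label{lm:variation}
If $\operatorname{diam}A\leq r\leq1$, then $\cD E\geq-6\big(1+r^2\Lambda(A)\big)V$.
\end{lm}

\begin{proof}
For a solution of $x_1+x_2=x_3+x_4$ in $A$, write $w=\prod_i\sqrt{q(x_i)}$ and $y_i=y(x_i)$. If $t_1+t_2=t_3+t_4$, the second derivative of $\prod_i(1+st_i)^{1/2}$ at $s=0$ is
\begin{align*}
\frac14\Big(\sum_it_i\Big)^2-\frac12\sum_it_i^2=t_1t_2+t_3t_4 .
\end{align*}
Taking $t_i=\xi_j\cdot y_i$, and using the symmetry between the two pairs, we get
\begin{align}\label{eq:DE}
\cD E=2\sum_{x_1+x_2=x_3+x_4}w\;y_1\cdot y_2 .
\end{align}
The trivial solutions, those with $x_1\in\{x_3,x_4\}$, contribute
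\begin{align*}
2\Big|\sum_xq(x)y(x)\Big|^2-\sum_xq(x)^2|y(x)|^2\geq-V
\end{align*}
to the sum in \eqref{eq:DE}.

For a nontrivial solution put $h=x_1-x_3$, $h'=x_1-x_4$ and $m=(x_1+x_2)/2$. We have $|m|^2=1-|x_1-x_2|^2/4\geq3/4$. So these three vectors are nonzero, and they are orthogonal by Lemma \ref{lm:rectangle}. Let $n=m/|m|$, and let $P_h$ denote the orthogonal projection onto $h^\perp$. Then
\begin{align}\label{eq:three}
y_1\cdot y_2=P_hy_1\cdot P_hy_2+P_{h'}y_1\cdot P_{h'}y_2-(n\cdot y_1)(n\cdot y_2).
\end{align}

Consider the first term. Once $h\neq0$ is fixed, $x_1$ and $x_4$ range independently over $A\cap(A+h)$, and $P_hy_2=P_hy_4$ because $x_2=x_4-h$. The sum of $w\,P_hy_1\cdot P_hy_2$ over these solutions is therefore
\begin{align*}
\Big|\sum_{x\in A\cap(A+h)}\sqrt{q(x)q(x-h)}\;P_hy(x)\Big|^2\geq0 .
\end{align*}
The trivial solutions among them have $x_1=x_4$. Summed over all $h$, they contribute at most $\sum_{x,x'}q(x)q(x')|y(x)|^2=V$. Hence the first term of \eqref{eq:three} contributes at least $-V$ to the sum over nontrivial solutions. Exchanging $x_3$ and $x_4$ gives the same bound for the second term.

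For the third term, let $x,x'\in A$. Then $x-x'$ is orthogonal to $(x+x')/2$. This midpoint and $m$ both lie in the convex hull of $A$, so they are at distance at most $r$. It follows that $|m\cdot(x-x')|\leq r|x-x'|$. Averaging over $x'$, we get
\begin{align*}
|n\cdot y(x)|\leq\frac{2r}{\sqrt3}\,g(x),\qquad g(x)=\sum_{x'}q(x')|x-x'| .
\end{align*}
By Cauchy--Schwarz and \eqref{eq:V}, $\sum_xq(x)g(x)^2\leq2V$. Applying \eqref{eq:Holder} with $f_1=f_2=g\sqrt q$ and $f_3=f_4=\sqrt q$, we find that the third term contributes at most $\frac83r^2\Lambda(A)V$ in absolute value.

Altogether $\cD E\geq-2\big(3+\frac83r^2\Lambda(A)\big)V$, which implies the lemma.
\end{proof}

\subsection{Shrinking the cap}

\begin{prop}\label{prop:shrink}
There is an absolute constant $C\geq1$ with the following property. Every nonempty set $A\subset\cE$ with $\operatorname{diam}A\leq r\leq1/2$ has a nonempty subset $A'$ with $\operatorname{diam}A'\leq r^2$ and
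\begin{align*}
(1-Cr)\,\Lambda(A)\leq\Lambda(A')+C\log(1/r).
\end{align*}
\end{prop}

\begin{proof}
Put $\Lambda=\Lambda(A)$, $B=20(1+r^2\Lambda)$ and $\eta=r^6/4$. Let $q$ maximize the continuous function
\begin{align*}
G=E-B\log(V+\eta)
\end{align*}
among probability vectors on $A$. Along each line $q_{j,s}$, the function $G$ is smooth near $s=0$ and has a maximum there. Hence $\cD G(q)\leq0$. If $V(q)\geq\eta$, then Lemmas \ref{lm:logV} and \ref{lm:variation} would give
\begin{align*}
\cD G(q)\geq-6(1+r^2\Lambda)V(q)+\tfrac13B\,V(q)>0 .
\end{align*}
Therefore $V(q)<\eta$.

Every probability vector on $A$ has $V\leq r^2$. Comparing $q$ with a maximizer of $E$, we obtain
\begin{align}\label{eq:compare}
\Lambda\leq E(q)+B\log(1+r^2/\eta)=E(q)+O\big(\log(1/r)+r\Lambda\big).
\end{align}
Let $A'=\{x\in A\mid|x-\bar x|\leq r^2/2\}$, where $\bar x$ is the mean of $q$. By Chebyshev's inequality, $q(A\setminus A')\leq4V(q)/r^4\leq r^2$. In particular $A'$ is not empty. Split the exponential sum with coefficients $\sqrt{q(x)}$ into its parts on $A'$ and on $A\setminus A'$. The triangle inequality in $L^4$ gives
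\begin{align*}
E(q)^{1/4}\leq\Lambda(A')^{1/4}+r\Lambda^{1/4}.
\end{align*}
Since $\Lambda(A')\leq\Lambda$, this implies $E(q)\leq\Lambda(A')+15r\Lambda$. Inserting this in \eqref{eq:compare} proves the proposition.
\end{proof}

\subsection{The fourth moment: proof of Theorem \ref{thm:main}}

Let $r_0=1/(4C)$ and $r_{j+1}=r_j^2$. The set $\cE$ can be partitioned into $O(1)$ sets of diameter at most $r_0$. By the triangle inequality, it suffices to show that $\Lambda(A_0)\ll\sqrt{\log2N}$ for each such set $A_0$.

Proposition \ref{prop:shrink} produces sets $A_0\supset A_1\supset\cdots$ with $\operatorname{diam}A_j\leq r_j$ and
\begin{align*}
(1-Cr_j)\,\Lambda(A_j)\leq\Lambda(A_{j+1})+C\log(1/r_j).
\end{align*}
We have $\prod_j(1-Cr_j)\geq1-2Cr_0=\frac12$ and $\sum_{j<J}\log(1/r_j)\leq\log(1/r_J)$. Combining this with \eqref{eq:cap}, we get for every $J\geq0$
\begin{align*}
\Lambda(A_0)\leq2\Lambda(A_J)+2C\log(1/r_J)\ll\frac{\log2N}{\log(1/r_J)}+\log(1/r_J).
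\end{align*}
Let $J$ be the least index with $\log(1/r_J)\geq\sqrt{\log2N}$. Since $\log(1/r_j)$ doubles at each step, $\log(1/r_J)\ll\sqrt{\log2N}$, and the theorem follows.\qed

\subsection{Arbitrary flat tori: proof of Corollary \ref{coro:flat}}

After choosing a basis of the dual lattice, the frequencies of $\varphi$ lie in $A=\{x\in\Z^3\mid Q_M(x)=\lambda^2\}$, where $Q_M$ is a positive definite real form. If $Q_M$ is proportional to a rational form, then Theorem \ref{thm:main} applies with $N\ll_M\lambda^2$.

Otherwise write $Q_M=\sum_j\vartheta_jQ_j$, with rational forms $Q_j$ and real numbers $\vartheta_j$ that are linearly independent over $\Q$. Each $Q_j$ is constant on $A$, and the $Q_j$ span a space of dimension at least two. Hence a nonzero quadratic form $P$ vanishes on $A$.

Use $Q_M$ as the Euclidean structure, so that $A$ lies on a sphere. For $k\neq0$, the points $x\in A$ with $k-x\in A$ lie on a circle of this sphere with center $k/2$, possibly reduced to a point. Distinct $k$ give distinct circles. By B\'ezout's theorem, at most two circles of positive radius on the sphere are contained in $\{P=0\}$, and any other circle meets this set in at most four points. So, with $\|\varphi\|_2=1$, Cauchy--Schwarz gives
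\begin{align*}
\big|\widehat{\varphi^2}(k)\big|^2\leq4\sum_x|c_x|^2|c_{k-x}|^2
\end{align*}
for all but three values of $k$. Each exceptional value has $|\widehat{\varphi^2}(k)|\leq1$. Therefore $\|\varphi\|_4^4\leq7$.\qed

\end{document}
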